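# Exotic group structures on the quantum 3-sphere and their spectral triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all compact quantum group structures on the $C^*$-algebra of quantum $SU(2)$. Besides Woronowicz's groups $SU_q(2)$, $0<|q|<1$, there are exactly three. One is governed by the golden ratio. The other two belong to an infinite family of compact quantum groups attached to finite fields, whose underlying spaces are quantum lens spaces. Each of these new groups has a 3-summable equivariant spectral triple on its $L_2$-space with nontrivial Chern character, and has none of smaller dimension there. For the three structures on the sphere, such triples represent every odd $K$-homology class.

**AMS Subject Classification No.:** 46L67, 58B34, 46L87, 19K33

**Keywords.** Compact quantum group, quantum sphere, spectral triples.

## 1 Introduction

When Woronowicz introduced $SU_q(2)$ ([19]), he observed that its $C^*$-algebra is the same for all $q$ with $|q|<1$. There is thus a single noncommutative space, the quantum 3-sphere, carrying a one-parameter family of group laws. The ordinary 3-sphere has only one group law up to isomorphism, because a compact group that is a manifold is a Lie group.

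Chakraborty & Pal ([5]) asked whether a given compact quantum group has an equivariant Dirac operator. For $SU_q(2)$, $0<q<1$, they found one on the $L_2$-space, of dimension three and with nontrivial Chern character. Connes ([7]) computed its local index formula, using the algebra at $q=0$ as a model. Isospectral Dirac operators were then constructed for $SU_q(2)$ in [8], and for $q$-deformations of simple Lie groups by Neshveyev & Tuset ([12]).

All this work starts from a Lie group. So do the classification theorems in [1] and [15], which prescribe the fusion rules. Results that start from the $C^*$-algebra alone have mostly been obstructions (see [6]), and at $q=0$ the usual coproduct gives only a quantum semigroup (see [9]). This leaves open whether the quantum sphere, and the three-dimensional geometry found on it in [5], belong to $SU_q(2)$ alone.

We show that they do not. Section 3 gives explicit coproducts for a quantum group $G_\varphi$, where $\varphi$ is the golden ratio, and for quantum groups $G_{\mathbb F}^{\pm}$, where $\mathbb F$ is any finite field with at least three elements. In Section 4 we find their irreducible representations and construct their Dirac operators. The last two sections prove the main result, Theorem 5.1: *every compact quantum group structure on the quantum 3-sphere is isomorphic to some $SU_q(2)$, or to one of $G_\varphi$, $G^+_{\mathbb F_3}$, $G^-_{\mathbb F_3}$.* Nothing is assumed about fusion rules, growth or finite generation.

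The group $G_\varphi$ is an instance of Banica's quantum automorphism groups of inclusions ([2]). The new point in its construction is that this instance lives on the quantum sphere. The groups $G_{\mathbb F}^\pm$ were suggested by the Tambara–Yamagami categories ([17]). The Dirac operators follow the pattern of [5]. The classification borrows the idea of a tidy subgroup from Willis ([18]), and the downward basic construction from subfactor theory.

Throughout, $\varphi=(1+\sqrt5)/2$, and a product of subspaces means the linear span of the products.

## 2 Preliminaries

Let $\mathcal A$ be the universal $C^*$-algebra generated by $s$ and $v$ subject to
$$s^*s=1,\qquad v^*v=vv^*=1-ss^*. \tag{2.1}$$
These are the relations of $SU_q(2)$ at $q=0$, and $\mathcal A\cong C(SU_q(2))$ for $|q|<1$ ([19]). Put $P=ss^*$ and $p=1-P$.

The ideal $\mathcal J$ generated by $p$ is $C(\mathbb T,\mathcal K)$, and $\mathcal A/\mathcal J=C(\mathbb T)$. The infinite dimensional irreducible representations $\pi_\omega$, $\omega\in\mathbb T$, send $s$ to the unilateral shift and $v$ to $\omega p$. Their sum is faithful. A projection in $\mathcal J$ has the same finite *rank* in every $\pi_\omega$. Since a circle does not embed in a proper subset of itself, *every surjective endomorphism of $\mathcal A$ is injective*.

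For $l\ge1$ put $\mathcal A^{(l)}=C^*(s^l,\mathcal J)$. This is the algebra of a quantum lens space of order $l$ ([10]), and $\mathcal A^{(1)}=\mathcal A$.

For compact quantum groups we follow [13]. Write $\mathcal O$ for the Hopf $*$-algebra of matrix coefficients, $\epsilon$ for the counit, $h$ for the Haar state, and $\mathcal H$ for its GNS space, with norm $\|\cdot\|_2$. Representations are finite dimensional and unitary. The dual of $\mathcal O$ is $\mathcal U=\prod_V B(V)$, taken over irreducible $V$, with coproduct $\hat\Delta$. Matrix coefficients are written $C_{x,y}(A)=\langle x,Ay\rangle$.

Let $\rho\in\mathcal U$ be the Woronowicz character $f_{-1}$, and let $d(V)=\operatorname{Tr}_V\rho$ be the quantum dimension. Let $x,y$ be unit eigenvectors of $\rho$ in an irreducible $V$, with eigenvalues $\rho_x,\rho_y$. Then $C=C_{x,y}$ satisfies
$$h(C^*C)=\frac{\rho_x}{d(V)},\quad h(CC^*)=\frac{\rho_y^{-1}}{d(V)},\quad h(bC)=\rho_x\rho_y\,h(Cb),\quad S^2C=\frac{\rho_y}{\rho_x}C. \tag{2.2}$$
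If $V$ is irreducible and $Q$ projects $U\otimes V$ onto a subrepresentation $W$, then
$$(\operatorname{Tr}_U(\rho\,\cdot)\otimes\mathrm{id})(Q)=\frac{d(W)}{d(V)}\,1. \tag{2.3}$$
By Frobenius reciprocity, every irreducible summand $V'$ of $U\otimes V$ has $d(U)^{-1}\le d(V')/d(V)\le d(U)$. So there are at most $d(U)^2$ summands.

A *coideal* is a subspace $Z\subset\mathcal O$ with $\Delta Z\subset\mathcal O\otimes Z$. Products and adjoints of coideals are coideals. Every coideal is a direct sum of irreducible ones. These are the columns $\{C_{x,y}:x\in V\}$ with $V$ irreducible and $y\neq0$, and we identify the class of such a column with that of $V$. For every nonzero coideal,
$$1\in Z^*Z,\qquad 1\in ZZ^*,\qquad \epsilon(Z)\ne0. \tag{2.4}$$

As in [5], an operator on $\mathcal H$ is *equivariant* if it commutes with the regular representation. We take the side for which these are the operators $\partial(A):C_{x,y}\mapsto C_{x,Ay}$, $A\in\mathcal U$. The projection onto the closure of a coideal is equivariant.

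## 3 New quantum groups

Let $\mathcal C=\mathbb Ce_{00}\oplus M_2(\mathbb C)$ and $\mathcal C_0=\operatorname{span}(1,e_{11})$. Let $\psi$ be the diagonal state with
$$\psi(e_{00})=\frac1{2\varphi^2},\qquad \psi(e_{11})=\frac12,\qquad\psi(e_{22})=\frac1{2\varphi}.$$

**Proposition 3.1.** *There is a compact quantum group $G_\varphi=(\mathcal A,\Delta)$ with $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$, where*
$$u=\begin{pmatrix}sP&sv^*&v^*\\ \varphi^{-1/2}sp&P-\varphi\,sps^*&ps^*\\ \varphi^{-1}v&\varphi^{-1/2}vs^*&Ps^*\end{pmatrix}.$$
*It is universal among quantum groups acting on $\mathcal C$ and preserving $\mathcal C_0$ and $\psi$.*

*Proof*: Call a unital $*$-homomorphism $\tau:\mathcal C\to\mathcal R\otimes\mathcal C$, with $\mathcal R$ a $C^*$-algebra, a *symmetry* if $\tau(\mathcal C_0)\subset\mathcal R\otimes\mathcal C_0$ and $(\mathrm{id}\otimes\psi)\tau=\psi(\cdot)1$. For a symmetry,
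$$\tau(e_{11})=P\otimes e_{11}+p\otimes(1-e_{11})$$
with complementary projections $P,p\in\mathcal R$. Moreover $\tau$ is determined by
$$\tau(e_{21})=w\otimes e_{00}+a\otimes e_{11}+b\otimes e_{12}+c\otimes e_{21}+w'\otimes e_{22}.$$
The identity $e_{21}=(1-e_{11})e_{21}e_{11}$ says that $w,w'\in P\mathcal Rp$, $a\in p\mathcal RP$, $b\in p\mathcal Rp$ and $c\in P\mathcal RP$. Invariance of $\psi$ at $e_{21}$ says that $a=0$ and $w'=-w/\varphi$. Since $\varphi^{-1}+\varphi^{-2}=1$, the identity $e_{21}^*e_{21}=e_{11}$ becomes
$$w^*w=p,\quad c^*c=P,\quad c^*w=0,\quad b^*b=p/\varphi,$$
and invariance at $e_{22}=e_{21}e_{21}^*$ becomes
$$bb^*=p/\varphi,\qquad cc^*+ww^*=P.$$
There are no other conditions. The elements $v=\varphi^{1/2}b^*$ and $s=c+wv$ then satisfy (2.1). Conversely, (2.1) gives a solution with $c=sP$, $w=sv^*$ and $b=\varphi^{-1/2}v^*$. Thus $\mathcal A$ carries the universal symmetry $\tau$.

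Since $(\mathrm{id}\otimes\tau)\tau$ is a symmetry, there is a unique $\Delta$ with $(\Delta\otimes\mathrm{id})\tau=(\mathrm{id}\otimes\tau)\tau$. Put $b_1=e_{21}$, $b_2=1-e_{11}-\varphi e_{22}$ and $b_3=\varphi^{-1/2}e_{12}$. The formulas above give $\tau(b_i)=\sum_ju_{ij}\otimes b_j$, whence the formula for $\Delta$. Multiplying out, with $vs=v^*s=0$, shows that $u$ is unitary. Finally $u_{ij}^*=\varphi^{(j-i)/2}u_{4-i,4-j}$, and the entries generate $\mathcal A$. So we have a compact matrix quantum group. $\Box$

Next let $\mathbb F$ be a finite field with $m+1\ge3$ elements. Fix $\lambda=\pm m^{-1/2}$ and a nondegenerate bicharacter $\langle\cdot,\cdot\rangle$ on $\mathbb F^\times$. The bicharacter is symmetric because $\mathbb F^\times$ is cyclic, and it is unique for $\mathbb F_3$.

Let $\Gamma=\widehat{\mathbb F}\rtimes\mathbb F^\times$. Its group algebra is generated by the minimal projections $p_a$ $(a\in\mathbb F)$ of $\mathbb C[\widehat{\mathbb F}]$ and by unitaries $t_c$ $(c\in\mathbb F^\times)$, with $t_cp_at_c^*=p_{ca}$. Let it act on $\mathbb C^{2m}$, with orthonormal basis $x_a,y_a$ $(a\in\mathbb F^\times)$, by
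$$p_0x_a=x_a,\quad t_cx_a=\langle c,a\rangle x_a,\qquad p_ay_a=y_a,\quad t_cy_a=y_{ca}. \tag{3.1}$$

Let $C(G_{\mathbb F}^\pm)$ be the universal $C^*$-algebra generated by $\mathbb C[\Gamma]$ and the entries of a unitary matrix $u$ on $\mathbb C^{2m}$ such that
$$u=\begin{pmatrix}(\alpha_{ab})&(\beta_{ab})\\ (\lambda\beta^*_{ab})&(\alpha^*_{ab})\end{pmatrix},\qquad g\,u_{\xi,\eta}=u_{g\xi,g\eta}\quad(g\in\Gamma). \tag{3.2}$$
Here $u_{\xi,\eta}=\langle\xi,u\eta\rangle$, and $\pm$ is the sign of $\lambda$.

**Proposition 3.2.** *The formulas $\Delta g=g\otimes g$ and $\Delta u_{ij}=\sum_k u_{ik}\otimes u_{kj}$ define a compact quantum group $G_{\mathbb F}^\pm$. Its $C^*$-algebra is $\mathcal A^{(l)}$ with $l=|\mathbb F|-2$. In particular $C(G^\pm_{\mathbb F_3})\cong\mathcal A$.*

*Proof*: The formulas preserve unitarity and both conditions in (3.2), the first because $\lambda$ is real. That condition also says that $(u_{ij}^*)$ is conjugate to $u$ by a scalar matrix. This proves the first assertion.

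Put $s_a=\alpha_{a1}$, and let $p'_a\le p_0$ be the minimal projection of $\mathbb C[\Gamma]$ on which $t_c=\overline{\langle c,a\rangle}$. The second condition in (3.2) is equivalent to
$$\alpha_{ab}=s_{a/b}t_b^*,\quad \beta_{ab}=\langle a,b\rangle\,t_b\beta_{11}t_a^*,\quad s_a=p_a's_ap_{1-a},\quad\beta_{11}=p_1\beta_{11}p_{-1}.$$
Cutting the diagonal entries of $uu^*=u^*u=1$ by these projections gives
$$s_a^*s_a=p_{1-a},\quad s_as_a^*=p'_a,\quad\beta_{11}^*\beta_{11}=p_{-1},\quad\beta_{11}\beta_{11}^*=p_1. \tag{3.3}$$
Conversely, assume (3.3). Then
$$\sum_b\alpha_{ab}\alpha_{a'b}^*=\delta_{aa'}p_0,\qquad \sum_b\beta_{ab}\beta_{a'b}^*=\delta_{aa'}(1-p_0),$$
$$\sum_b\alpha_{ab}^*\alpha_{a'b}=\delta_{aa'}(1-p_{-a}),\qquad\sum_b\beta_{ab}^*\beta_{a'b}=m\,\delta_{aa'}p_{-a},$$
and $\alpha_{ab}\beta_{a'b}=\beta_{ab}\alpha_{a'b}=0$. So $uu^*=1$. The corresponding sums over $a$ give $u^*u=1$. The algebra is therefore presented over $\mathbb C[\Gamma]=\bigoplus_a\mathbb Cp'_a\oplus M_m(\mathbb C)$ by (3.3).

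Let $v=\beta_{-1,1}^*$, a unitary in the corner defined by $p_1$. List as $w_0,w_1,\dots$ first the $m$ elements $t_ap_1$, with $w_0=p_1$. Then list, for $j=0,1,\dots$ in turn, the $l$ elements $s_1^js_at_{1-a}$ with $a\ne1$, in a fixed order. These are partial isometries with source $p_1$ and mutually orthogonal ranges.

The elements $w_iv^kw_j^*$, $k\in\mathbb Z$, span an ideal, modulo whose closure the algebra is generated by the unitary $s_1$. The assignment
$$w_iv^kw_j^*\mapsto s^iv^ks^{*j},\qquad s_1\mapsto s^{l+m}s^{*m}$$
realizes the relations in $\mathcal A^{(l)}$. It is an isomorphism on the closed ideal and on the quotient, hence an isomorphism. $\Box$

## 4 Equivariant spectral triples

**Definition 4.1.** A nonzero finite dimensional coideal $Y$ is *tidy* if $B=Y^*Y$ satisfies $BY=YB=Y$. We then put $Y^0=B$ and $B_n=Y^nY^{*n}$.

It follows from (2.4) that $B=B_0\subset B_1\subset\cdots$ are unital $*$-algebras, and that $Y^n$ is a Morita equivalence between $B_n$ and $B$. Also $Y^*Y^n=Y^{n-1}$ for $n\ge1$.

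For the rest of this section $G$ is $G_\varphi$, with $l=1$, or $G_{\mathbb F}^\pm$, with $l=|\mathbb F|-2$. Let $Y$ be the span of the first column of $u$.

- For $G_\varphi$, it has basis $sP,sp,v$. Here $B$ is spanned by $P$ and $p$, and $P-p$ is group-like. Put $f=p$.
- For $G_{\mathbb F}^\pm$, it has basis $s_a,\beta_{a1}^*$, and $B=\mathbb C[\widehat{\mathbb F}]$. Put $f=p_1$.

In both cases the basis consists of partial isometries with orthogonal ranges. Each has as its source a minimal projection of $B$, and its range lies under one. Hence $Y$ is tidy. If we regard the basis elements as edges between the minimal projections of $B$, the paths of length $n$ form a basis of $Y^n$.

The only edge into $f$ is the loop $v$. There are $l$ further edges out of $f$, and exactly one edge out of every other vertex $f'$. So
$$fY^n=\mathbb Cv^n,\qquad\dim Y^nf=1+nl,\qquad\dim Y^nf'=1. \tag{4.1}$$
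Note also that $Y$ generates $\mathcal O$ as a $*$-algebra.

**Proposition 4.2.** *Apart from the one-dimensional representations, the irreducible representations of $G$ are the $Y^n$, $n\ge1$. Their dimensions are $\dim B+nl$. The one-dimensional representations form the group $\mathbb Z_2$ for $G_\varphi$, and $\Gamma$ for $G^\pm_{\mathbb F}$.*

*Proof*: The algebra $B$ is spanned by a finite abelian group $H$ of group-like elements. Right multiplication by $H$ normalizes the algebra of comodule endomorphisms of $Y^n$. An endomorphism fixed by $H$ is left multiplication by some $b\in B_n$ with $\Delta b=1\otimes b$, so it is scalar. By averaging projections, $Y^n$ has no nontrivial $H$-stable subcomodule.

Every nonzero endomorphism that is an eigenvector of $H$ is therefore invertible. If its eigencharacter were nontrivial, it would map $Y^nf$ onto some $Y^nf'$, contrary to (4.1). So $Y^n$ is irreducible.

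For $n\geq1$ let $\mathcal H_n$ be the coefficient space of $Y^n$. Let $\mathcal H_0$ be $B$ for $G_\varphi$, and $\mathbb C[\Gamma]=B_1$ for $G_{\mathbb F}^\pm$. The entries of $u$ lie in $Y+B_1+Y^*$ in the first case, and in $YB_1+B_1Y^*$ in the second. So for $n\geq 1$ they multiply $Y^n$, and with it the coalgebra $\mathcal H_n$ that it generates, into
$$\mathcal H_{n-1}+\mathcal H_n+\mathcal H_{n+1}.$$
They also multiply $\mathcal H_0$ into $\mathcal H_1$. Hence $\mathcal O=\bigoplus_n\mathcal H_n$. $\Box$

Thus the irreducible representations of $G_\varphi$ have dimensions $1,1,3,4,5,\dots$. The groups $G^\pm_{\mathbb F_3}$ have six of dimension one, and one of each dimension $4,5,6,\dots$.

Let $\ell$ act on $\mathcal H_n$ as $n+1$. For $j\ge0$, let $\Pi_j$ be the projection onto the closure of $\sum_{n\ge0}Y^nB_j$. It commutes with $\ell$. Put
$$D_j=(1-2\Pi_j)\,\ell,\qquad\gamma=v+1-f .$$

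**Theorem 4.3.** *Each $(\mathcal O,\mathcal H,D_j)$ is an equivariant odd spectral triple with $|D_j|^{-3}\in\mathcal L^{(1,\infty)}$. The compression of the unitary $\gamma$ to $\Pi_j\mathcal H$ has index $-(1+jl)$, so the Chern character is nontrivial. No equivariant spectral triple for $\mathcal O$ on $\mathcal H$ is $r$-summable for $r<3$.*

*Proof*: Equivariance is clear. Summability follows from $\dim\mathcal H_n\asymp n^2$.

Let $y\in Y$. Since $y$ moves $\mathcal H_n$ by at most one step, $[\ell,y]$ is bounded. Now $y$ preserves $\Pi_j\mathcal H$, and $y^*$ maps $Y^nB_j$ into $Y^{n-1}B_j$ for $n\geq1$. So $[\Pi_j,y]$ vanishes on all but finitely many $\mathcal H_n$. It follows that $[D_j,y]$ is bounded.

The spaces $Y^nB_j$ are mutually orthogonal, because they have different weights under right translation by the circle of characters of $C(G)$. By (4.1),
$$f\Pi_j\mathcal H=\bigoplus_{n\ge0}v^nfB_j .$$
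So $\gamma$ restricts to an isometry of $\Pi_j\mathcal H$ with cokernel $fB_j=v^jY^{*j}$. The dimension of this space is $\dim Y^jf=1+jl$.

Finally, let $\partial(A)$ have bounded commutators with $\mathcal O$, and let $U$ be the representation given by $u$. Then
$$u^*(1\otimes\partial(A))u=(\mathrm{id}\otimes\partial)\hat\Delta(A).$$
So $\hat\Delta(A)-1\otimes A$ is bounded on $U\otimes V$, uniformly in $V$. By induction, $\partial(A)$ has norm $O(n)$ on $\mathcal H_n$. This excludes $r<3$. $\Box$

**Corollary 4.4.** *For $G_\varphi$ and $G^\pm_{\mathbb F_3}$, every element of $K^1(\mathcal A)$ is represented by a 3-summable equivariant spectral triple on $\mathcal H$.*

*Proof*: We have $K_0(\mathcal A)=\mathbb Z$ and $K_1(\mathcal A)=\mathbb Z[\gamma]$. By [16], pairing with $\gamma$ identifies $K^1(\mathcal A)$ with $\mathbb Z$. The operators $\ell$ and $\pm D_j$ give every integer. $\Box$

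## 5 Group structures on the quantum sphere

**Theorem 5.1.** *Every compact quantum group $(\mathcal A,\Delta)$ is isomorphic either to $SU_q(2)$ for some real $q$ with $0<|q|<1$, or to one of $G_\varphi$, $G^+_{\mathbb F_3}$, $G^-_{\mathbb F_3}$. These three are not isomorphic to each other or to any $SU_q(2)$.*

The second sentence follows from Proposition 4.2, since the sign of $\lambda$ tells whether the unique four-dimensional irreducible representation is of real or quaternionic type. We now fix $(\mathcal A,\Delta)$ and prove the first.

Every nonzero quotient of $\mathcal A$ has a character, and in particular the reduced algebra has one. By [3], this implies that $h$ is faithful and that $\mathcal A$ is the enveloping $C^*$-algebra of $\mathcal O$.

The characters of $\mathcal A$ form a compact group $T$ homeomorphic to the circle, hence isomorphic to it. Put $I=\mathcal O\cap\mathcal J$, so that $\mathcal O/I=\mathbb C[z,z^{-1}]$. An element of $\mathcal A$ restricting to $z$ on $T$ has Fredholm index $\pm1$ in each $\pi_\omega$.

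Representations split into integer weight spaces $U_\mu$ under $T$. Since $\rho^{it}\in T$, we have $\rho=\kappa^{\mathrm{wt}}$ for some $\kappa>0$. For weight vectors $x,y$, we call $\operatorname{wt}x$ and $\operatorname{wt}y$ the *left* and *right weights* of $C_{x,y}$, and their sum its *degree*. Let $\mathcal O_n$ be the coideal of elements of right weight $n$.

Elements with unequal left and right weights lie in $I$. Modulo the Hopf $*$-ideal they generate we have $S^2=\mathrm{id}$, so the Haar state of the quotient is a faithful trace. Every trace on $\mathcal A$ kills $\mathcal J$, so that ideal is $I$. Comparing weights in a product, we get:

$$\text{the elements with unequal weights generate } I \text{ as a left ideal.} \tag{5.1}$$

If $\kappa$ were $1$, then $h$ would be a faithful trace, which is impossible. We orient $T$ so that $\kappa>1$.

**Lemma 5.2.** *For $b\in I$ there are numbers $\eta_n$, tending to $0$ as $n\to+\infty$, such that $\|bx\|_2\le\eta_n\|x\|_2$ for all $x$ of degree $n$.*

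*Proof*: We may take $b$ homogeneous. On $\mathcal J$ write
$$h=\int\operatorname{Tr}(Q_\omega\pi_\omega(\cdot))\,d\mu(\omega),$$
with density operators $Q_\omega$ and a measure $\mu$ of full support. By (2.2), for almost every $\omega$ and all homogeneous $x$,
$$\pi_\omega(x)Q_\omega=\kappa^{\deg x}Q_\omega\pi_\omega(x).$$
For such $\omega$, irreducibility shows that the Hilbert space is the sum of the eigenspaces $L_k$, $k\ge0$, of $Q_\omega$ for the values $\kappa^{-k}\|Q_\omega\|$. An element of degree $n$ maps $L_k$ into $L_{k+n}$. These $\omega$ are dense in $\mathbb T$, so the circle action defined by the degree is $C(\mathbb T)$-linear on $\mathcal J$.

Choose $w\in\mathcal O$ of degree $-2$ restricting to $z^{-1}$. Then $b'=1-w^*w$ lies in $\mathcal J$, has degree zero, and acts as the identity on $L_0$.

Consider the elements $byb'$ with $y\in\mathcal J$, $\|y\|\le1$. They can be approximated uniformly by $C(\mathbb T)$-combinations of finitely many fixed matrix units, with uniformly bounded coefficients. By the Riemann–Lebesgue lemma, their components of degree $k$ tend to zero as $k\to\infty$, uniformly in $y$.

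Every rank one contraction $L_0\to L_k$ lifts to such a $y$ of degree $k$. Hence $\|\pi_\omega(b)|_{L_k}\|\to0$ uniformly in $\omega$. If $x$ has degree $n$, the range of $\pi_\omega(x)$ lies in $\bigoplus_{k\ge n}L_k$. Therefore $x^*b^*bx\le\eta_n^2x^*x$ with $\eta_n\to0$. $\Box$

**Proposition 5.3.** *If $I\ne I^2$, then $(\mathcal A,\Delta)\cong SU_q(2)$ for some $0<|q|<1$.*

*Proof*: By (5.1), elements of $I$ with equal weights lie in $I^2$. Thus
$$\mathcal O/I^2=\mathbb C[z^{\pm1}]\oplus I/I^2,$$
where the first summand is the subalgebra of equal weights. Using $*$ and multiplication by powers of $z$, we find $r>0$ such that the component $R$ of weights $(r,0)$ is nonzero.

For $x\in R$ we have $\Delta x=x\otimes1+z^r\otimes x$ up to terms of second order in $I$. Hence $S^2x=z^{-r}xz^r$. By (2.2), this equals $\kappa^{-r}x$. So conjugation by $z$ is diagonalizable on $R$, with eigenvalues of the form $\kappa\zeta$, where $\zeta^r=1$.

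Choose a nonzero eigenfunctional $A$ on $R$, with eigenvalue $\kappa\zeta$. Extend it by $A(xz^k)=A(x)$, and by zero on the other components. Put $K=\rho^{-1/2}$, $E=AK$ and $q=\kappa^{-r/2}$. Then $E\in\mathcal U$ raises weights by $r$, and
$$\hat\Delta E=E\otimes K+\zeta^{\mathrm{wt}}K^{-1}\otimes E,\qquad KEK^{-1}=qE .$$

It follows that $Z=[E,E^*]$ satisfies $\hat\Delta Z=Z\otimes K^2+K^{-2}\otimes Z$. So $Z$ vanishes on $I^2$. Having weight zero, it vanishes on $I$, and is thus a function of the weight. The coproduct formula then forces $Z=c(K^{-2}-K^2)$. Here $c>0$, because $\operatorname{Tr}(\mathrm{wt}\cdot Z)=r\operatorname{Tr}(E^*E)$.

After rescaling, $E,E^*,K$ satisfy the relations of $U_q(\mathfrak{su}_2)$. The spectrum of $K=q^{\mathrm{wt}/r}$ therefore lies in $q^{\mathbb Z/2}$, and $r$ is $1$ or $2$. Dualizing gives a Hopf $*$-homomorphism from $\mathcal O$ to $\mathcal O(SO_q(3))$ if $r=1$, and to $\mathcal O(SU_{\zeta q}(2))$ if $r=2$. For the identification of the coproduct with $\zeta=-1$ as that of $SU_{-q}(2)$, see [14]. The map is onto, since its image contains the coefficients of a representation having the weight $1$.

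In $C(SO_q(3))$, the function $z$ lifts to the square of a diagonal generator of $SU_q(2)$. This has index $\pm2$ in the infinite dimensional irreducible representations, so $r=1$ is impossible. For $r=2$ we obtain a surjection $\mathcal A\to C(SU_{\pm q}(2))\cong\mathcal A$, which must be injective. $\Box$

For the other case we need the fusion rules for large weights. The *top* of an irreducible representation is its largest weight.

**Lemma 5.4.** *There are irreducible representations $V_n$, $n\ge n_0$, of top $n$, such that for every $U$,*
$$U\otimes V_n\cong\bigoplus_\mu(\dim U_\mu)\,V_{n+\mu}\quad\text{for all large }n .$$

*Proof*: Let $\|\cdot\|_1$ be the norm on $\mathcal O$ dual to the operator norm in $\mathcal U$. It is submultiplicative, and it is the sum of the trace norms of the Fourier components. Let $b\in\mathcal O$ have definite weights, and let $y,y'$ be unit weight vectors of an irreducible representation. By (2.2) and the bounds following (2.3),
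$$\|bC_{y,y'}\|_1\asymp\|bC_{y,y'}\|_2/\|C_{y,y'}\|_2, \tag{5.2}$$
with constants depending only on $b$. Indeed, only boundedly many Fourier components occur, each of bounded rank.

Fix $U$. Let $V$ be irreducible of top $n$, and let $o(1)$ refer to $n\to\infty$, uniformly in $V$. The summands of $U\otimes V$ have top $n+O(1)$, by Frobenius reciprocity.

For an orthonormal weight basis $x_i$ of $U$, the ideal $I$ contains $C_{x_i,x_j}$ for $i\ne j$. It also contains $C_{x_i,x_i}-C_{x_j,x_j}$ when the two weights agree. Lemma 5.2 and (5.2) give the following statement.

$(\ast)$ Let $W\subset V$ be the sum of the weight spaces within a fixed distance of the top. The compression to $U\otimes W$ of any contraction $A\in\mathcal U$ is within $o(1)$ of $\bigoplus_\mu1_{U_\mu}\otimes B(W)$.

Let $\Pi\in\mathcal U$ project each irreducible representation onto its top weight space. We claim that
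$$\|\hat\Delta(\Pi)-1\otimes\Pi\|=o(1)\quad\text{on }U\otimes V. \tag{5.3}$$
Let $x\in U_\mu$ and $y\in\Pi V$ be unit vectors. By $(\ast)$, any homogeneous contraction in $\mathcal U$ that strictly raises weights sends $x\otimes y$ to a vector of norm $o(1)$. Taking rank one operators with range in a top weight space, we see that $x\otimes y$ is within $o(1)$ of the range of $\hat\Delta(\Pi)$.

Conversely, let $y'$ be a unit top vector of a summand $V'$. Its components along the $x_i$ are images of vectors in $\bar U\otimes y'$ under an intertwiner $\bar U\otimes V'\to V$ of bounded norm. By what was just shown, they are within $o(1)$ of $\Pi V$. This proves (5.3).

Fix a weight $\mu$ of $U$ and a unit vector $x\in U_\mu$. Let $V'$ run over the distinct summands of top $n+\mu$. By $(\ast)$ and (5.3), compression to $x\otimes\Pi V$ is injective on $\bigoplus_{V'}B(\Pi V')$ for large $n$. Therefore
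$$\sum_{V'}(\dim\Pi V')^2\le(\dim\Pi V)^2 .$$
Applying this to $V\subset\bar U\otimes V'$ gives $\dim\Pi V\le\dim\Pi V'$. So there is at most one $V'$, and it has $\dim\Pi V'=\dim\Pi V$. By (5.3), it occurs exactly $\dim U_\mu$ times, and there are no summands with other tops.

Now fix a self-conjugate $U'$ containing the trivial representation and the weight $1$. Start from any $V_{n_0}$ of large top, and let $V_{n+1}$ be the summand of $U'\otimes V_n$ of top $n+1$. For arbitrary $U$, apply the uniqueness just proved to $U\oplus U'^{\otimes k}$, where $k$ bounds the absolute values of the weights of $U$. $\Box$

Choose unit top vectors $y_n\in V_n$, and put $a_n=C_{y_n,y_n}$.

**Proposition 5.5.** *If $I=I^2$, then every $b\in I$ satisfies $ba_n=0$ for all large $n$.*

*Proof*: Put
$$\delta_n=\kappa^{-n}d(V_n)=\|a_n\|_2^{-2},\qquad g_n=\delta_{n+1}-\delta_n,\qquad\nu_n(b)=\|ba_n\|_2/\|a_n\|_2 .$$
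Then $\delta_{n+1}\asymp\delta_n$. Lemma 5.4 gives, for large $n$,
$$\sum_\mu\dim U_\mu\,\kappa^\mu(\delta_{n+\mu}-\delta_n)=0. \tag{5.4}$$
So $g_n$ eventually satisfies a linear recurrence with constant coefficients. Let $M$ be at least its order, and put $G_n=\sum_{|j|\le M}|g_{n+j}|$. Running the recurrence in either direction gives $G_{n\pm1}=O(G_n)$.

Let $N\in\mathcal U$ act on each irreducible representation as the top minus the weight. Its eigenvalues are nonnegative integers. By (2.3) and (5.4),
$$\bigl(\operatorname{Tr}_U(\rho\,\cdot)\otimes a_n\bigr)(\hat\Delta N)=\sum_\mu\mu\dim U_\mu\,\kappa^\mu\Bigl(\frac{\delta_{n+\mu}}{\delta_n}-1\Bigr)=O(G_n/\delta_n).$$
Thus for $x\in U_\mu$, the squared distance from $x\otimes y_n$ to the $V_{n+\mu}$-isotypic component is $O(G_n/\delta_n)$. If $x$ and $x'$ have different weights, it follows that $\|C_{x,x'}a_n\|_1^2=O(G_n/\delta_n)$. By (5.1) and (5.2),
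$$\nu_n(b)^2=O(G_n/\delta_n)\qquad(b\in I). \tag{5.5}$$
For $b,b'\in I$, Lemma 5.2 gives $\nu_n(b'b)\le o(1)\,\nu_n(b)$. Since $I=I^2$, we may replace $O$ by $o$ in (5.5).

Now take $U=V_k$, with matrix $(u_{ij})$ in an orthonormal weight basis beginning with $y_k$. For large $n$, the space $U_k\otimes y_n$ lies in the $V_{n+k}$-isotypic component. So (2.3) gives $\delta_{n+k}\ge\delta_n$, and (2.2) gives $\|u_{11}a_n\|_2^2\le1/\delta_{n+k}$. Hence
$$0\le1-\frac{\delta_n}{\delta_{n+k}}\le1-\nu_n(u_{11})^2=\sum_{i\ne1}\nu_n(u_{i1})^2=o(G_n/\delta_n).$$
Using two consecutive values of $k$, we get $g_n=o(G_n)$, and therefore $G_n=o(G_n)$. So $G_n=0$ for large $n$, and (5.5) finishes the proof. $\Box$

## 6 The case $I=I^2$

We assume from now on that $I=I^2$. By a *subalgebra* we shall mean a finite dimensional unital $*$-subalgebra $B\subset\mathcal O_0$ that is a coideal. We write $e\in B$ for the minimal central projection with $\epsilon(e)=1$. Then $(1-e)B\subset I$.

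**Lemma 6.1.**

1. *Every finite dimensional coideal in $\mathcal O_0$ generates a subalgebra.*
2. *Let $B$ be a subalgebra. If an irreducible coideal $Z$ contains $x\ne0$ with $ex=x$, then $BZ=Z$. For large $n$, we have $BZ=Z$ for all coideals $Z\subset\mathcal O_n$.*
3. *If $X\subset\mathcal O_1$ is a nonzero finite dimensional coideal, then $\mathcal O_0=\bigcup_nX^nX^{*n}$ and $\mathcal O_n=X^n\mathcal O_0$ for $n\ge1$. In particular $X$ generates $\mathcal O$ as a $*$-algebra.*
4. *$\mathcal O_1$ contains a tidy coideal.*

*Proof*: 1. Let $B$ be the unital $*$-algebra generated. By Proposition 5.5, there is an $n$ with $ba_n=\epsilon(b)a_n$ for all $b\in B$. So $\epsilon|_B$ is a multiple of $h(a_n^*\cdot a_n)$, which vanishes on all but finitely many isotypic components. By (2.4), $B$ is finite dimensional.

2. The set $\{x\in Z:Bx\subset Z\}$ is the kernel of a comodule map from $Z$ to $\operatorname{Hom}(B,\mathcal O/Z)$. If nonzero, it is all of $Z$. An irreducible coideal in $\mathcal O_n$ contains an element $C_{y,y}$ of degree $2n$. The projection $1-e\in I$ has degree zero. Apply Lemma 5.2 with $b=1-e$ and $x=(1-e)C_{y,y}$. It shows that $(1-e)C_{y,y}=0$ once $\eta_{2n}<1$.

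3. For any subalgebra $B$ and large $n$, we have $B\subset BX^nX^{*n}=X^nX^{*n}$. Also $\mathcal O_n\subset X^nX^{*n}\mathcal O_n\subset X^n\mathcal O_0$.

4. Take $X$ as in part 3. The spaces $X^{*n}X^n$ increase with $n$. They stabilize, because $(X^*X)X^n=X^n$ for large $n$. Let $B$ be the subalgebra they generate. Inserting $1\in XX^*$ between the factors of a product shows that $X^*BX\subset B$. Then $Y=XB$ satisfies $Y^*Y=B$ and $BY\subset XX^*BXB\subset Y$. $\Box$

Let $Q_i$ be the density of $h$ on the $i$th matrix block of a subalgebra $B$. Then
$$\operatorname{Tr}(Q_i^{-1})=d(B)\quad\text{for every }i. \tag{6.1}$$
To see this, take an orthonormal basis $b_k$ of $B$ for the inner product $h(ab^*)$, and compute $\sum b_k^*b_k$. A basis of matrix units gives the left side on block $i$. A basis of matrix coefficients gives the right side, by (2.2).

Let $Y\subset\mathcal O_1$ be tidy, and let $e_n\in B_n$ be the support of $\epsilon$. Number the blocks of $B$ from $0$, with block $0$ equal to $\mathbb Ce$. Transport the numbering to $B_n$ by $Y^n$.

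Block $0$ is the only block not contained in $\mathcal J$. So $Ye=\mathbb Cc$, where $c^*c=e$ and $cc^*=e_1$. The element $c$ restricts to a multiple of $z$, so it has degree $2$ and index $\pm1$. Hence $e-e_1$ has rank one, and
$$d(B_1)/d(B)=h(e)/h(e_1)=\kappa^2 .$$
We arrange that $e-e_1$ lies in block $1$ of $B_1$. Let $\Lambda_{ij}$ be the multiplicity of block $i$ of $B$ in block $j$ of $B_1$.

**Lemma 6.2.** *One of the following holds:*
$$\text{(A)}\quad\Lambda=\begin{pmatrix}1&1\\0&1\end{pmatrix},\ \ \kappa=\varphi;\qquad\qquad\text{(B)}\quad\Lambda=\begin{pmatrix}1&1&0\\0&0&1\\0&0&1\end{pmatrix},\ \ \kappa=\sqrt2 .$$

*Proof*: Row $0$ of $\Lambda$ is $(1,1,0,\dots)$, and $\Lambda_{i0}=0$ for $i\geq 1$. For $i\ge1$, the minimal projections in block $i$ of $B$ and of $B_1$ have the same rank $r_i$, and $r_i=\sum_j\Lambda_{ij}r_j$. Put $n_j=\sum_{i\ge1}\Lambda_{ij}$, so that $n_j\ge1$ for $j\ge2$. Summing over $i$, and using $r_1=1$, we get
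$$n_1+\sum_{j\ge2}r_j(n_j-1)=1. \tag{6.2}$$

Suppose that $n_j=1$ for some $j\ge2$, and choose such a $j$ with $r_j$ largest. By (6.2), $r_j$ is then the largest of all the $r_i$. The unique $i$ with $\Lambda_{ij}=1$ must have $r_i=r_j$. So block $i$ of $B$ coincides with block $j$ of $B_1$. This contradicts (6.1), since $d(B_1)>d(B)$.

Now (6.2) leaves only the two matrices displayed. In case (A), (6.1) for block $1$ reads
$$h(e_1)^{-1}=h(e)^{-1}+h(e-e_1)^{-1},$$
which gives $\kappa=\varphi$. In case (B) it reads $h(e_1)=h(e-e_1)$, which gives $\kappa^2=2$. $\Box$

Each $YB_n$ is again tidy, and every inclusion $B_n\subset B_{n+1}$ has the same matrix $\Lambda$.

Write the last block of $B_n$ as $\operatorname{End}(W_n)$. An eigenvector of the density of $h$ with eigenvalue $\kappa^{-t}$ will be said to have *level* $t$. Then $W_n\subset W_{n+1}$, compatibly with levels. For $n\ge1$ exactly one basis vector is added, and its level is $2n+\mathrm{const}$. The last block of the bimodule $Y^nB_j$ is $\operatorname{Hom}(W_j,W_{n+j})$. By (2.2), the degree of a matrix unit in it is the difference of the levels.

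A *$B$-module* will mean a finite dimensional left $B$-module in the category of $\mathcal O$-comodules. We use three standard facts about modules over such an algebra, which is a connected Q-system (see [4]).

- The modules form a semisimple category with Frobenius reciprocity.
- A simple module has an equivariant $B$-valued inner product, unique up to a scalar.
- $d(B_1\otimes_BM)=d(B_1)d(M)/d(B)$.

The *vector* of a module lists the multiplicities in it of the irreducible representations of $B$. For a nonzero module all entries are positive, because its inner products span a nonzero invariant ideal, which contains $1$ by (2.4).

Restriction from $B_1$ to $B$ acts on vectors by $\Lambda$, and induction acts by $\Lambda^t$. The equivalence $Y\otimes_B-$ from $B$-modules to $B_1$-modules preserves vectors. We have $Y^{n+1}\cong Y\otimes_BY^n$. The module $B$ is simple, and its vector is its list of block sizes, which we call the *shape* of $Y$.

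**Lemma 6.3.** *Suppose that a simple $B_1$-module $M$ is not simple over $B$. Then $M\cong B_1\otimes_BM'$, by multiplication, for some $B$-submodule $M'$. In case (B) there are two such submodules, with vectors $(f_0,f_1,f_2)$ and $(f_0,f_2,f_1)$. If $M=Y$, then $M'$ is tidy, $M'M'^*=B$, and the block sizes of $M'^*M'$ are given by the vector of $M'$.*

*Proof*: Choose a simple summand $M'$ with $d(M')\le d(M)/2$, and write $B_1\otimes_BM'=M\oplus N$. If $N\ne0$, then $N$ contains $M'$ by reciprocity. So
$$\kappa^2d(M')\ge d(M)+d(M')\ge3d(M').$$
This is impossible, because $\kappa^2<3$.

In case (B) we get $d(M')=d(M)/2$, and the same argument applies to a complement of $M'$. The vector of the complement is obtained by applying $\Lambda\Lambda^t-1$.

Finally let $M=Y$. The inner product $yy'^*$ on $Y$ is a multiple of the one induced from $M'$. So $M'M'^*=B$. It follows that $B'=M'^*M'$ satisfies $M'B'=M'$. Also $B'\subset Y^*Y=B$, so $B'M'=M'$. The last assertion follows from Morita equivalence. $\Box$

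**Lemma 6.4.** *If every $Y^n$ is a simple $B$-module, then the last block of $B$ has size $1$.*

*Proof*: Let $k=\dim W_0$. By Lemma 6.1(2), $Y^n$ is an irreducible coideal for large $n$. The left weights of $\operatorname{Hom}(W_0,W_n)\subset Y^n$, counted with multiplicity, include $k$ arithmetic progressions of step $2$. Each runs from $-n+O(1)$ to $n+O(1)$.

For large $n$ of suitable parity, the weight $0$ occurs. Then $Y^n$ embeds in $\mathcal O_0$, and hence in some $B_{j+1}/B_j$ with $j\ge1$. The weights of this quotient are $0$ and plus or minus the differences between the new level in $W_{j+1}$ and the levels in $W_j$. With a bounded number of exceptions, these are distinct even integers. This forces $k=1$. $\Box$

**Proposition 6.5.** *There is a tidy coideal in $\mathcal O_1$ of shape $(1,1)$ in case (A), and of shape $(1,1,1)$ in case (B).*

*Proof*: (A) Choose $Y$ of shape $(1,k)$ with $k$ least. Induced modules have vectors of the form $(f_0,f_0+f_1)$. By Lemma 6.3 and minimality, $Y$ is simple over $B$. For $n\geq1$ the $B_1$-module $Y\otimes_BY^n$ has vector $(1+nk,k)$, which is not of induced form. So every $Y^n$ is simple over $B$, by induction. Lemma 6.4 gives $k=1$.

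(B) For any tidy $Y$, the shape of $YB_1$ has the form $(1,1,k)$. Choose $Y$ of such a shape with $k$ least, and suppose that $k\ge2$.

We first show that $Y$ is not simple over $B$. Suppose that it is. Then $B_1\otimes_BY=Y\oplus N$, where $N$ contains no copy of $Y$. The vector of $N$ is $(1,1,k)$, so $N$ is simple.

We have $e_1(B_1\otimes_BY)=e_1\otimes eY$. The space $eY$ is spanned by $c$ and by a partial isometry from the unit of block $1$ of $B$ to $e-e_1$. By (6.1) and (2.2), both have degree $2$, and so left weight $1$. Hence $N$ has a nonzero functional $\chi$, supported in weight $1$, with $\chi(bx)=\epsilon(b)\chi(x)$ for $b\in B_1$. Composing the coaction with $\mathrm{id}\otimes\chi$ embeds $N$ in $\mathcal O_1\cong Y\otimes_B\mathcal O_0$.

Thus $\mathcal O_0$ contains a simple $B$-module with vector $(1,1,k)$ that is not isomorphic to $B$. It embeds in some $B_{j+1}/B_j$. But the vector of the $B$-module $B_j$ has last entry $k+j$, so that of $B_{j+1}/B_j$ has last entry $1$. This contradicts $k\geq 2$.

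Induced modules have vectors of the form $(f_0,f_0,f_1+f_2)$. So Lemma 6.3 gives tidy coideals of shapes $(1,k_1,k_2)$ and $(1,k_2,k_1)$, where $k_1+k_2=k$ and $k_1\ge k_2$. The numberings of the blocks agree, since block $1$ is the only one-dimensional block of $B$ inside $\mathcal J$. By minimality, $k_2\ge2$.

For the coideal of shape $(1,k_1,k_2)$, the vectors of the successive powers are
$$(1,k_1,k_2)\qquad\text{and}\qquad(1+k_1+jk_2,\,k_2,\,k_2),\quad j\ge0 .$$
None has equal first and second entries. So all the powers are simple by Lemma 6.3. This contradicts Lemma 6.4. $\Box$

**Proof of Theorem 5.1.** By Proposition 5.3, we may assume $I=I^2$. Take $Y$ as in Proposition 6.5.

It suffices to find a Hopf $*$-homomorphism from $\mathcal O(G_\varphi)$ or $\mathcal O(G^\pm_{\mathbb F_3})$ to $\mathcal O$ whose image contains the coefficients of a representation having the weight $1$. Such a map is onto by Lemma 6.1(3). It then extends to a surjection $\mathcal A\to\mathcal A$, which is injective.

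*Case (A).* Here $B_1=\mathbb Ce_1\oplus M_2(\mathbb C)$, with $e_{11}=1-e$ and $e_{22}=e-e_1$. By (6.1), $h(e)=1/2$, and so $h(e_1)=1/(2\varphi^2)$. Thus $(B\subset B_1,h)$ is $(\mathcal C_0\subset\mathcal C,\psi)$, and $\Delta|_{B_1}$ is a symmetry. Proposition 3.1 gives the homomorphism. The element $e_{21}$ has left weight $1$, as required.

*Case (B).* Here $B=\mathbb C^3$, with $h$ uniform. Also $B_1=\mathbb C^2\oplus M_2(\mathbb C)$, and $h$ is tracial on it. After a common shift, the levels of $W_j$ for $j\ge1$ are
$$0,\,0,\,2,\,4,\dots,2(j-1).$$

So $B_1$ has only the weight $0$. For $j\ge1$, the quotient $B_{j+1}/B_j$ has nonzero weights and a one-dimensional zero weight space. Every irreducible constituent of $\mathcal O_0$ has the weight $0$, so these quotients are irreducible. It follows that $B_1$ is the span of the coefficients of all representations that are trivial on $T$. It is therefore a Hopf $*$-subalgebra.

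A noncommutative semisimple Hopf algebra of dimension six is the group algebra of $S_3$ ([11]). Thus we may identify $B\subset B_1$ with $\mathbb C[\widehat{\mathbb F}_3]\subset\mathbb C[\Gamma]$, so that $e=p_0$.

The coideal $Y$ has dimension $4$. Its weight $1$ part is $eY$, on which $\Gamma$ acts by its two characters. On the weight $-1$ part, $\Gamma$ acts by its two-dimensional irreducible representation. The vector $(1,1,1)$ is not of induced form, so $Y$ is simple over $B$. Every irreducible coideal in $Y$ meets $eY$, and is thus $B$-stable by Lemma 6.1(2). So $Y$ is a column $\{C_{x,y_0}\}$ of an irreducible representation $V$ with weights $1,1,-1,-1$.

Both $V$ and $\bar V$ occur twice in $\mathcal O_1=\bigcup_jYB_j$. From the list of levels, $YB_{j+1}/YB_j$ has a one-dimensional weight $1$ space for $j\ge1$, so it contains neither. Since $\dim YB_1=8$, we conclude that $\bar V\cong V$.

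For $g\in\Gamma$ we have $gY=Y$. So there is a unique unitary $L_g$ on $V$ that fixes $y_0$ and satisfies
$$g\,C_{x,y}=C_{L_gx,L_gy}.$$
These unitaries form a representation of $\Gamma$ preserving weights. It is irreducible on the weight $-1$ space, and is the sum of the two characters on the weight $1$ space. Choose an orthonormal basis $y_1,y_2$ of the weight $-1$ space as in (3.1).

Self-conjugacy gives an invertible antilinear map $J$ such that $C_{x,y}^*=C_{J^{*-1}x,Jy}$ and $J^2=\lambda$ is a real scalar. It exchanges the two weight spaces, and is a multiple of an antiunitary on each. Normalize it so that the vectors $x_a=Jy_a$ are orthonormal. In the basis $x_a,y_a$ the matrix of $V$ then has the block form in (3.2), and (2.2) gives $\lambda=\pm2^{-1/2}$.

It remains to find the action of $t_2$ on $x_1,x_2$. The known action of $\widehat{\mathbb F}_3$ gives $\beta_{ab}=\beta_{ab}p_{-a}\ne0$. Comparing right supports in
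$$t_2\beta_{ab}=C_{L_{t_2}x_a,\,y_{2b}},$$
we see that $L_{t_2}$ is diagonal on $x_1,x_2$. So it equals $\pm\operatorname{diag}(1,-1)$ there. If the sign is negative, multiply $L$ by the sign character and replace $x_2,y_2$ by their negatives.

Now all of (3.1) and (3.2) hold. This gives a Hopf $*$-homomorphism from $\mathcal O(G^\pm_{\mathbb F_3})$ to $\mathcal O$ whose image contains the coefficients of $V$. $\Box$

**Remark 6.6.** The classical lens space $S^3/\mathbb Z_l$ is a group only for $l\le2$. By Proposition 3.2, its quantum analogue is a quantum group whenever $l+2$ is a prime power. We do not know the full set of $l$ for which this happens.
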